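# A trace Paley–Wiener theorem for the Gan–Gross–Prasad periods of $p$-adic unitary groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ whose residue field has $q$ elements, let $E$ be a quadratic extension of $F$, and let $n\ge1$. For each of the two Hermitian spaces $V$ of dimension $n$, let $V'$ be the orthogonal sum of $V$ and of a line spanned by a vector of norm 1. We embed $U(V)$ diagonally in $G_V=U(V)\times U(V')$. The relative character of an irreducible tempered representation $\pi$ of $G_V$ is
$$J_\pi(f_V)=\int_{U(V)}\operatorname{tr}\big(\pi(h)\pi(f_V)\big)\,dh,\qquad f_V\in C_c^\infty(G_V).$$
These are the local distributions in the Ichino–Ikeda formula and on the spectral side of the Jacquet–Rallis trace formula. For a pair $f=(f_V)$ and a tempered $L$-parameter $t$, let $J_t(f)$ be the sum of the $J_\pi(f_V)$ over both $V$ and over the packets of $t$.

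We determine the functions $t\mapsto J_t(f)$.

For ordinary characters, this problem was solved by Bernstein, Deligne and Kazhdan [BDK]. For relative characters, one expects the answer to involve the $L$-function of the spherical variety (cf. [SV] and the introduction of [C]). Sakellaridis [S] confirmed this in rank one, in terms of orbital integrals, by comparison with a Kuznetsov formula whose space of test functions is enlarged according to this $L$-function. In higher rank, Delorme, Harinck and Sakellaridis [DHS] proved a matrix Paley–Wiener theorem for a class of spherical varieties. Recently Coutens [C] proved a scalar theorem for the distributions on $GL_m(E)$ formed with one Whittaker functional and one $GL_m(F)$-period. In her case no pole occurs. We know of no earlier description in arbitrary rank for the Gan–Gross–Prasad periods.

The set $\Phi$ of all parameters of $U_n\times U_{n+1}$ is a disjoint union of *families*, each obtained from a discrete parameter of a Levi subgroup by complex unramified twists. A family $\mathcal O$ is an affine variety, with coordinate ring $\mathbb C[\mathcal O]$. We write $t^0$ for the parameter obtained from $t$ by forgetting the monodromy operator, and $L(s,t)$ for the Rankin–Selberg factor of the base change of $t$ to $GL_n(E)\times GL_{n+1}(E)$.

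**Main Theorem.** *A function on the tempered parameters is of the form $t\mapsto J_t(f)$ if and only if it equals $A(1/2,t)$, for a function $A:\Phi\to\mathbb C(q^{-s})$ such that:*

1. *On each family $\mathcal O$, one has $A(s,t)/L(s,t)\in\mathbb C[\mathcal O][q^{\pm s}]$, and $A$ is zero on almost all families.*
2. *$A(s,t)=A(s,t^0)$ for all $t\in\Phi$.*

The theorem also holds at split places, that is, for $GL_n(F)\times GL_{n+1}(F)$.

Define the height of a parameter as the sum of the squares of the sizes of the Jordan blocks of its monodromy operator. We obtain an intrinsic characterization of the Ichino–Ikeda normalizing factor, for arbitrary ramification.

**Corollary.** *Consider the $f$ such that $J_t(f)$ vanishes on all families of height greater than that of $\mathcal O$. The functions $J_t(f)$ which they give on $\mathcal O$ are exactly the elements of*
$$\frac{L(1/2,t)}{L(1,t,\mathrm{Ad})}\;\mathbb C[\mathcal O].$$

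The proof goes as follows. By the transfer of W. Zhang [Zh1] and the character identity of Beuzart-Plessis [BP2], we may work on general linear groups. There the relative character is obtained by applying two zeta integrals to a kernel, which is a Whittaker function in each variable.

To each family we attach an idempotent of the Hecke algebra. Its kernel vanishes where the standard module is reducible. The central point (Proposition 3) is that, after division by the equation of this locus, the kernel generates the Whittaker model of the standard module at *every* point of the family. The Nullstellensatz then provides test functions with prescribed leading terms.

On the other hand, the leading term of any $A$ is divisible by $L(1,t,\mathrm{Ad})^{-1}$, because the scheme of Weil–Deligne parameters is a reduced complete intersection (Proposition 6). An induction on the height ends the proof. The filtration used here is analogous to the Gordon filtration of shuffle algebras (cf. [FHHSY]).

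The case $n=1$ shows why the variable $s$ is needed. Suppose $E/F$ unramified. Take the trivial parameter of $U_1$ and, for $U_2$, either the unramified parameter with base change $(u,u^{-1})$ or the Steinberg parameter. Call these $t_u$ and $t_{St}$, so that $t_{St}^0=t_q$. With $y=q^{-2s}$,
$$L(s,t_u)=\frac1{(1-uy)(1-u^{-1}y)},\qquad L(s,t_{St})=\frac1{1-q^{-1}y}.$$
The conditions say that $A(s,t_u)=p(u,s)L(s,t_u)$, with $p(q,s)$ divisible by $1-qy$. Hence $A(1/2,t_u)$ is an arbitrary symmetric Laurent polynomial. The number $A(1/2,t_{St})$ is a multiple of $\partial_sp(q,1/2)$ and can be prescribed independently.

The last section gives the corresponding theorem for $GL_m(F)\backslash GL_m(E)/GL_m(F)$.

## 2. Notation, definitions

### 2.1. Multisegments

We treat two cases together. In the *non-split case*, $E/F$ is quadratic and $U_m$ is the quasi-split unitary group. In the *split case*, $U_m=GL_m$ and we put $E=F$. Let
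$$G=\prod_iGL_{n_i}(E),\qquad U=\prod_iU_{n_i},\qquad\mathcal H=C_c^\infty(G),\qquad \nu=|\det|_E,\qquad X=q^{-s}.$$
Definitions given for one factor extend to products: $L$-factors are multiplied and heights are added. We use the local Langlands correspondence for $GL_m$ throughout, and that for unitary groups ([Mo], [KMSW]) to define packets.

A segment is an essentially square integrable representation $\delta=[\rho,\rho\nu^{a-1}]$, with $\rho$ a cuspidal representation of some $GL_d(E)$. Its length is $a$ and its height is $da^2$. Let $\mathcal M$ be the set of multisegments $t=\{\delta_1,\dots,\delta_r\}$ of $G$.

We denote by $h(t)$ the sum of the heights, by $t^\vee$ the contragredient, and by $t^0\in\mathcal M$ the cuspidal support. The standard module is $S(t)$, and its unique irreducible quotient is $\pi(t)$. If the $\delta_i$ are unitary, $t$ is called tempered, and then $S(t)=\pi(t)$. One has (cf. [Z], Theorem 7.1, and [R]):

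> **(2.1)** Replacing two linked segments by their union and intersection preserves $t^0$ and increases $h$. The representation $\pi(t)$ occurs once in $S(t)$. The other constituents are of the form $\pi(t')$ with $h(t')>h(t)$.

Fix unitary segments $\delta_1,\dots,\delta_r$, and let $\chi=(\chi_i)$ run over the torus $T$ of $r$-tuples of unramified characters. The set $\mathcal O$ of all $t_\chi=\{\delta_i\chi_i\}$ is a *family* of $\mathcal M$. It is the quotient of $T$ by a finite group, and its tempered points are Zariski dense.

Each Bernstein component contains finitely many families. We write $t\prec\mathcal O$ if $t$ is in the same component as $\mathcal O$ and $h(t)<h(\mathcal O)$.

Choose a base point $\rho$ in each inertial class of cuspidal representations, and let $o(\rho)$ be the number of unramified characters fixing it. For $\delta=[\rho\chi,\rho\chi\nu^{a-1}]$, put $u(\delta)=\chi(\varpi_E)^{o(\rho)}$. Then:

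> **(2.2)** The algebra $\mathbb C[\mathcal O]$ is generated by the power sums $\Sigma_{c,j}(t)=\sum_{\delta\in t,\ \delta\in c}u(\delta)^j$, where $c$ is an inertial class of segments and $j\in\mathbb Z$.

The cuspidal families, those where $t=t^0$, form the Bernstein variety. We view the Bernstein center $\mathfrak Z$ as the algebra of functions $t\mapsto z(t^0)$ on $\mathcal M$, with $z$ regular on this variety. These functions are regular on every family.

Put $D(t)=L(1,t\times t^\vee)^{-1}$. By [JPSS], Theorem 8.2, the function $L(1,\delta_i\chi_i\times(\delta_j\chi_j)^\vee)^{-1}$ of $\chi_i/\chi_j$ has simple zeros, located where the first segment precedes the second. Hence:

> **(2.3)** The function $D$ is square-free in $\mathbb C[T]$. It vanishes exactly where two segments are linked.

### 2.2. Parameters of unitary groups

We identify the set $\Phi$ of parameters of $U$ with a subset of $\mathcal M$. It is stable under $t\mapsto t^0$ and $t\mapsto t^\vee$. In the split case $\Phi=\mathcal M$.

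In the non-split case, consider a factor $U_m$. Write $\delta^*$ for the conjugate contragredient of $\delta$, and call $\delta$ *good* if it is conjugate self-dual of sign $(-1)^{m-1}$. By [GGP], Theorem 8.1, the elements of $\Phi$ are the multisegments
$$t=\{\delta_1,\delta_1^*,\dots,\delta_r,\delta_r^*,\sigma_1,\dots,\sigma_l\},\tag{2.4}$$
where the $\sigma_j$ are good and distinct. The $\sigma_j$ are determined by $t$, being its good segments of odd multiplicity. Twisting the $\delta_i$ gives the family of $\Phi$ through $t$. It is again a finite quotient of a torus, with dense tempered points.

> **(2.5)** If $\widetilde{\mathcal O}$ is a family of $\mathcal M$, restriction maps $\mathbb C[\widetilde{\mathcal O}]$ onto $\prod\mathbb C[\mathcal O]$, where $\mathcal O$ runs over the families of $\Phi$ contained in $\widetilde{\mathcal O}$.

Indeed, these families are closed, disjoint and finite in number, so it suffices to treat one of them. If $c\ne c^*$, the $\Sigma_{c,j}$ restrict to power sums in the free variables $u_i$. If $c=c^*$, duality has the form $u\mapsto\kappa/u$, and they restrict to $\sum_i(u_i^j+\kappa^ju_i^{-j})$ plus a constant. These functions generate the invariants.

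In the non-split case, $L(s,t,\mathrm{As})$ will denote the Asai factor of sign $(-1)^{m-1}$, for any $t\in\mathcal M$. For $t\in\Phi$, the Asai factor of the other sign is the adjoint factor of $U$ ([GGP], §7). Thus
$$L(s,t\times t^\vee)=L(s,t,\mathrm{As})\,L(s,t,\mathrm{Ad}),\qquad L(s,t^\vee,\mathrm{As})=L(s,t,\mathrm{As}),\qquad t\in\Phi.\tag{2.6}$$
For tempered $t$, all the factors considered here are finite when $\operatorname{Re}s>0$.

### 2.3. Whittaker models

Let $N\subset P$ be the upper unipotent subgroup and the product of the mirabolic subgroups of $G$. Let $\psi$ be a generic character of $N$. In the non-split case we take it trivial on the matrices with entries in $F$.

By [JS], the Whittaker functional of $S(t)$, unique up to a scalar, embeds $S(t)$ in $C^\infty(N\backslash G,\psi)$. We denote the image by $\mathcal W(t,\psi)$. For tempered $t$, the scalar product $\int_{N\backslash P}W\overline{W'}$ is $G$-invariant [B], and $\overline{\mathcal W(t,\psi)}=\mathcal W(t^\vee,\psi^{-1})$.

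The Jacquet functionals give (cf. [CS], and [D], Theorem 1):

> **(2.7)** Realize the representations $I_\chi=\delta_1\chi_1\times\dots\times\delta_r\chi_r$ in one space $I$, by restriction to the standard maximal compact subgroup. There are $G$-maps $w_\chi:I_\chi\to C^\infty(N\backslash G,\psi)$, non-zero for every $\chi$, such that $(w_\chi v)(g)$ is regular in $\chi$ for all $v\in I$, $g\in G$.

The letter $K$ denotes a small open subgroup of this maximal compact subgroup. The lowest step of the Bernstein–Zelevinsky filtration ([BZ], §3) gives:

> **(2.8)** For every smooth representation $\mathsf V$ of $G$ there is a $P$-map $\iota:C_c^\infty(N\backslash P,\psi)\otimes \mathsf V_{N,\psi}\to \mathsf V$, natural in $\mathsf V$, such that the class of $\iota(\varphi\otimes x)$ in $\mathsf V_{N,\psi}$ is $\varphi(1)x$.

### 2.4. Zeta integrals

**Definition 1.** A *zeta integral* is a formal series $Z(s,\cdot)=\sum_kZ_kX^k$ of linear forms on $C^\infty(N\backslash G,\psi)$ with the following property. For every $K$, the restriction of $Z_k$ to right $K$-invariant functions is a finite combination of evaluations, and is zero for $k\ll0$.

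Let $L(s,t)$ be such that $L^{-1}\in1+X\,\mathbb C[\mathcal O][X]$ on every family. A set $\mathcal Z$ of zeta integrals *represents* $L$ if, for every $t\in\mathcal M$, the series $Z(s,W)$, with $Z\in\mathcal Z$ and $W\in\mathcal W(t,\psi)$, generate the $\mathbb C[X^{\pm1}]$-module $L(s,t)\mathbb C[X^{\pm1}]$.

Evaluation at 1 represents $L=1$. In the next two examples, the finiteness in Definition 1 holds because the simple roots are bounded on the support of a $K$-invariant Whittaker function.

> **(2.9)** Let $G=GL_n(E)\times GL_{n+1}(E)$, with $\psi$ trivial on the diagonal $N_n$. The integral
> $$Z_{RS}(s,W)=\int_{N_n\backslash GL_n(E)}W(g,g)\,\nu(g)^{s-1/2}\,dg$$
> represents the Rankin–Selberg factor $L_{RS}(s,t)$ ([JPSS], Theorem 2.7 and Proposition 9.4).

In the non-split case, let $H=\prod GL_{n_i}(F)$ and $\eta(h)=\prod\eta_{E/F}(\det h_i)^{n_i-1}$. Let $\epsilon h$ be the tuple of last rows of $h$.

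> **(2.10)** Flicker's integrals
> $$Z_\phi(s,W)=\int_{(N\cap H)\backslash H}W(h)\,\phi(\epsilon h)\,\eta(h)\,|\det h|_F^s\,dh,\qquad\phi\in C_c^\infty\Big(\prod F^{n_i}\Big),$$
> represent $L(s,t,\mathrm{As})$ ([M1], Theorem 4.26, and [M2]; see [AM], Theorem 3.3).

Both results hold for all standard modules, including the reducible ones.

Put $\beta(W)=\int_{(N\cap H)\backslash(P\cap H)}W\eta$. For tempered $t\in\Phi$, this integral converges on $\mathcal W(t,\psi^{\pm1})$ and is $(H,\eta)$-equivariant (cf. [M2], [AM], [BP2]). Integrating in stages, we get for such $t$ and a suitable measure:
$$Z_\phi(1,W)=\beta(W)\int\phi.\tag{2.11}$$

**Lemma 1.** *Consider a formal Laurent series, in one or two variables, with coefficients in $\mathbb C[T]$. If it is a Laurent polynomial at each unitary $\chi\in T$, then almost all its coefficients are zero.*

*Proof:* Each non-zero coefficient vanishes on a subset of measure zero of the compact torus. So there is a unitary $\chi$ at which none of them vanishes. $\square$

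## 3. Whittaker kernels

Let $f\in\mathcal H$ be $K$-bi-invariant and let $t$ be tempered. We set
$$W_{f,t}(g,g')=\sum_W\big(\pi(t)(f)W\big)(g)\,\overline{W(g')},$$
where $W$ runs over an orthonormal basis of $\mathcal W(t,\psi)^K$. This is an element of $\mathcal W(t,\psi)\otimes\mathcal W(t^\vee,\psi^{-1})$. If $f^{a,b}(g)=f(a^{-1}gb)$, then
$$W_{f^{a,b},t}(g,g')=W_{f,t}(ga,g'b).\tag{3.1}$$

The first part of the next proposition is a form of a theorem of Bushnell and Henniart.

**Proposition 1.** *(i) The function $t\mapsto W_{f,t}(g,g')$ is the restriction of a unique element of $\mathfrak Z$. Thus $W_{f,t}$ is defined for all $t\in\mathcal M$, and depends only on $t^0$.*

*(ii) Given $f_0\in\mathcal H$ and $\varphi'\in C_c^\infty(N\backslash P,\psi^{-1})$, there is $f\in\mathcal H$ such that $W_{f,t}(1,b)=\varphi'(b)\,W_{f_0,t}(1,1)$ for all $t$ and all $b\in P$.*

*Proof:* (i) By (3.1) we may take $g=g'=1$. Choose $\varphi\in C_c^\infty(N\backslash P,\psi)$, supported on $N(K\cap P)$, such that $\int_{N\backslash P}\varphi\overline W=\overline{W(1)}$ for all $K$-invariant Whittaker functions $W$.

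In $\mathcal W(t,\psi)$, the vector $W_\varphi=\iota(\varphi\otimes1)$ restricts to $\varphi$ on $P$. Its projection on the $K$-fixed vectors is therefore $\sum_W\overline{W(1)}\,W$, and
$$W_{f,t}(1,1)=\big(\pi(t)(f)W_\varphi\big)(1).$$
This is the scalar by which the endomorphism $x\mapsto[f\cdot\iota(\varphi\otimes x)]$ of the functor $\mathsf V\mapsto \mathsf V_{N,\psi}$ acts for $\mathsf V=\pi(t)$.

Now let $\mathsf V$ be the left regular representation on $\mathcal H$. Then $\mathsf V_{N,\psi}$ is a Gelfand–Graev representation under right translations, and by naturality our endomorphism commutes with them. By [BH], Theorem 4.3, it is induced by some $z\in\mathfrak Z$. As $\pi(t)$ is a quotient of $\mathcal H$, the scalar is $z(t)$. Uniqueness follows from the density of the tempered points.

(ii) Let $G$ act on $\mathcal H$ by $b\cdot f=f^{1,b}$. By (3.1), $f\mapsto W_{f,t}(1,1)$ is a $\psi^{-1}$-Whittaker functional. The element $f=\iota(\varphi'\otimes[f_0])$ has the required property. $\square$

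Let $\mathcal Z$ and $\mathcal Z'$ represent $L$ and $L'$, for $\psi$ and $\psi^{-1}$ respectively, and put $X'=q^{-s'}$. Let $\mathcal J(\mathcal Z,\mathcal Z')$ be the $\mathbb C[X^{\pm1},X'^{\pm1}]$-module generated by the functions
$$t\longmapsto\big(Z(s)\otimes Z'(s')\big)W_{f,t},\qquad Z\in\mathcal Z,\ Z'\in\mathcal Z',\ f\in\mathcal H.$$

**Proposition 2.** *An element of $\mathcal J(\mathcal Z,\mathcal Z')$ is a Laurent series with coefficients in $\mathfrak Z$. On each family $\mathcal O$ of $\mathcal M$, it belongs to*
$$L(s,t)\,L'(s',t^\vee)\;\mathbb C[\mathcal O][X^{\pm1},X'^{\pm1}].$$

*Proof:* The first assertion follows from Proposition 1 and Definition 1. After division by the two $L$-factors, the series is a Laurent polynomial at each tempered point, so Lemma 1 applies. $\square$

## 4. Statement of the main theorem

In the non-split case, fix a set $\mathcal Z$ representing a factor $L$. For $Z\in\mathcal Z$, $f\in\mathcal H$ and tempered $t\in\Phi$, put
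$$I_f^Z(s,t)=\big(Z(s)\otimes\beta\big)W_{f,t}.$$
In the split case, take $G$ as in (2.9) and $\mathcal Z=\{Z_{RS}\}$, and put
$$I_f^Z(s,t)=\big(Z_{RS}(s)\otimes Z_{RS}(s)\big)W_{f,t},\qquad L(s,t)=L_{RS}(s,t)\,L_{RS}(s,t^\vee).$$

**Definition 2.** We denote by $PW(L)$ the space of functions $A:\Phi\to\mathbb C(X)$ which satisfy conditions 1 and 2 of the Main Theorem for the factor $L$.

An element of $PW(L)$ is determined by its values at tempered points.

**Theorem 1.** *The functions $I_f^Z$ extend to elements of $PW(L)$, and they generate $PW(L)$ as a $\mathbb C[X^{\pm1}]$-module.*

In the split case, $J_t(f)$ is defined by the integral of the introduction, for the single pair $GL_n(F)\subset GL_n(F)\times GL_{n+1}(F)$.

**Theorem 2.** *Let $U=U_n\times U_{n+1}$ and $\mathcal Z=\{Z_{RS}\}$. In both cases, the functions $t\mapsto J_t(f)$ are exactly the functions $t\mapsto A(1/2,t)$ with $A\in PW(L)$.*

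## 5. Test functions attached to a family

In this section, $\mathcal O$ is a family of $\mathcal M$.

### 5.1. An idempotent

Parts (i) and (ii) of the following lemma go back to Schneider and Zink [SZ].

**Lemma 2.** *There is an idempotent $e\in\mathcal H$ with the following properties.*

*(i) It kills $S(t)$ unless $t\in\mathcal O$ or $t\prec\mathcal O$.*

*(ii) For $t\in\mathcal O$, it has rank one on $S(t)$ and on $\pi(t)$.*

*(iii) For every $p\in\mathbb C[\mathcal O]$, there is $e_p\in e\mathcal He$ which acts as $p(t)e$ on $S(t)$, for all $t\in\mathcal O$.*

*Proof:* By [BK1] and [BK2], there is an idempotent $e_0\in\mathcal H$ which kills the other Bernstein components and identifies that of $\mathcal O$ with the category of modules over $e_0\mathcal He_0$. This algebra is a tensor product of affine Hecke algebras of type $A$, one for each inertial class of cuspidal representations in each factor of $G$. The equivalence is compatible with parabolic induction and with unramified twists.

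It suffices to treat one such algebra $\mathbb H_m$, with parameter $v=q_E^{o(\rho)}$ and Bernstein generators $T_i,\theta_l$. For a suitable normalization, a segment $\delta$ of length $a$ corresponds to the character of $\mathbb H_a$ given by
$$T_i\mapsto-1,\qquad\theta_l\mapsto v^{1-l}u(\delta).$$

Let $\lambda$ be the partition of $m$ formed by the lengths of the segments in $\mathcal O$, and let $\lambda'$ be its transpose. Let $\mathbb H_{\lambda'}$ be the parabolic subalgebra of type $\lambda'$. We take for $e$ the idempotent of the character $T_i\mapsto v$ of the finite Hecke algebra of $\mathbb H_{\lambda'}$.

Let $t$ have segments of lengths $\mu=(a_i)$. By the Mackey formula, the restriction to $\mathbb H_{\lambda'}$ of the module attached to $S(t)$ has a filtration. It is indexed by the matrices $(b_{ik})$ of non-negative integers with row sums $a_i$ and column sums $\lambda'_k$. To get a subquotient, cut the $i$-th segment into consecutive pieces of lengths $b_{i1},b_{i2},\dots$, and induce the $k$-th pieces to the $k$-th block.

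On this subquotient, $e$ has rank one if all $b_{ik}\le1$, and is zero otherwise. By the Gale–Ryser theorem, such a matrix exists only if $\mu\le\lambda$ in the dominance order. Since $\mu<\lambda$ implies $\sum\mu_i^2<\sum\lambda_i^2$, this proves (i).

For $\mu=\lambda$ there is exactly one such matrix: $b_{ik}=1$ if and only if $k\le a_i$. So $e$ has rank one on $S(t)$. By (i) and (2.1), it kills the constituents other than $\pi(t)$. This proves (ii).

The sum of the $\theta_l^j$ over the $k$-th block is central in $\mathbb H_{\lambda'}$. It acts on the subquotient just found, hence on $eS(t)$, by
$$v^{j(1-k)}\sum_{a_i\ge k}u(\delta_i)^j.$$
Linear combinations of these functions give all the power sums (2.2). This proves (iii). $\square$

### 5.2. The kernel of the idempotent

Let $t\in\mathcal O$ satisfy $D(t)=0$. By (2.3) and (2.1), there is $t'$ with the same cuspidal support and greater height. By Lemma 2 (i), the kernel of $e$ vanishes at the tempered points of the family of $t'$, hence on that whole family. So $W_{e,t}=W_{e,t'}=0$. As $D$ is square-free, we can write
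$$W_{e,t}=D(t)\,R_t,\qquad t\in\mathcal O,\tag{5.1}$$
where $t\mapsto R_t(g,g')$ belongs to $\mathbb C[\mathcal O]$.

**Proposition 3.** *For every $t\in\mathcal O$, the function $R_t$ belongs to $\mathcal W(t,\psi)\otimes\mathcal W(t^\vee,\psi^{-1})$ and generates this representation of $G\times G$.*

*Proof:* Write $t=t_{\chi_0}$, and order the segments so that $I_{\chi_0}=S(t)$. Put
$$I'_\chi=(\delta_r\chi_r)^\vee\times\dots\times(\delta_1\chi_1)^\vee,$$
so that $I'_{\chi_0}=S(t^\vee)$. Let $w_\chi$ and $w'_\chi$ be the maps (2.7) for $\psi$ and $\psi^{-1}$. Choose $K$ such that $e$ is $K$-bi-invariant.

a) The map $w_{\chi_0}\otimes w'_{\chi_0}$ is injective on the finite dimensional space $I^K\otimes I'^K$. Evaluating at suitable points of $G\times G$, we obtain a square matrix, regular in $\chi$ and invertible on a Zariski neighbourhood $T'$ of $\chi_0$.

For unitary $\chi$, the function $R_{t_\chi}$ lies in $w_\chi(I^K)\otimes w'_\chi(I'^K)$. Inverting the matrix, we find a regular map $\zeta:T'\to I^K\otimes I'^K$ such that
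$$R_{t_\chi}=(w_\chi\otimes w'_\chi)\,\zeta(\chi).$$
This holds for unitary $\chi\in T'$, hence on all of $T'$. The first assertion follows.

b) Let $v\in I$ and $v'\in I'$. The integral $\int_{N\backslash P}(w_\chi v)(w'_\chi v')\,\nu^{s-1}$ is a Laurent series in $X$ with coefficients in $\mathbb C[T]$.

For unitary $\chi$, it is a Rankin–Selberg integral for $t_\chi\times t_\chi^\vee$, with a Schwartz function supported near $(0,\dots,0,1)$. It therefore belongs to $L(s,t_\chi\times t_\chi^\vee)\mathbb C[X^{\pm1}]$. By Lemma 1, the pairing
$$b_\chi(v,v')=D(t_\chi)\int_{N\backslash P}(w_\chi v)(w'_\chi v')$$
extends regularly to $T$. By density, it is a $G$-invariant pairing on $I_\chi\times I'_\chi$ for every $\chi$.

c) Write $\zeta(\chi)=\sum_jv_j(\chi)\otimes v'_j$. For unitary $\chi\in T'$, the definition of the kernel and (5.1) give
$$I_\chi(e)\,v=\sum_jb_\chi(v,v'_j)\,v_j(\chi),\qquad v\in I.\tag{5.2}$$
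By density, this also holds at $\chi_0$.

The pairing $b_{\chi_0}$ defines a $G$-map $S(t)\to S(t^\vee)^\vee$. The representation $\pi(t)$ is the only irreducible quotient of the source and the only irreducible subrepresentation of the target, and it occurs once in the source. Hence $b_{\chi_0}$ factors through $\pi(t)\times\pi(t^\vee)$.

If $\zeta(\chi_0)$ had zero image in $\pi(t)\otimes\pi(t^\vee)$, then (5.2) would show that $e$ kills $\pi(t)$. This contradicts Lemma 2 (ii). Now $S(t)\otimes S(t^\vee)$ is a standard module of $G\times G$, whose only irreducible quotient is $\pi(t)\otimes\pi(t^\vee)$. So it is generated by $\zeta(\chi_0)$. $\square$

### 5.3. Prescribed leading terms

**Proposition 4.** *Let $p\in\mathbb C[\mathcal O][X^{\pm1},X'^{\pm1}]$. There is an element of $\mathcal J(\mathcal Z,\mathcal Z')$ which vanishes at $t$ unless $t\in\mathcal O$ or $t\prec\mathcal O$, and which on $\mathcal O$ equals*
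$$L(s,t)\,L'(s',t^\vee)\,D(t)\,p.$$

*Proof:* For $a,b\in G$, $Z\in\mathcal Z$ and $Z'\in\mathcal Z'$, put
$$r(s,s',t)=\frac{\big(Z(s)\otimes Z'(s')\big)R_t(\,\cdot\,a,\,\cdot\,b)}{L(s,t)\,L'(s',t^\vee)}.$$
By Lemma 1, $r\in\mathbb C[\mathcal O][X^{\pm1},X'^{\pm1}]$.

Let $p_1\in\mathbb C[\mathcal O]$. By Lemma 2, (3.1) and (5.1), the test function $(e_{p_1})^{a,b}$ solves the problem for $p=p_1r$. So the problem can be solved for every $p$ in the ideal generated by all the functions $r$.

Fix $t\in\mathcal O$. By Proposition 3, the span of the $r(\cdot,\cdot,t)$ contains all the products
$$\frac{Z(s,W)}{L(s,t)}\cdot\frac{Z'(s',W')}{L'(s',t^\vee)},\qquad W\in\mathcal W(t,\psi),\ W'\in\mathcal W(t^\vee,\psi^{-1}).$$
By Definition 1, these products have no common zero. Thus the $r$ have no common zero on $\mathcal O\times\mathbb C^\times\times\mathbb C^\times$, and they generate the unit ideal. $\square$

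## 6. A result of Coutens

In this section we are in the non-split case. For tempered $t\in\Phi$, put
$$B_f(t)=\beta\big(W_{f,t}(1,\cdot)\big).$$
The following result is due to Coutens [C]. We prove it in our normalization, relying, as she does, on multiplicity one for an induced representation.

**Proposition 5.** *The function $B_f$ is the restriction of an element of $\mathfrak Z$.*

*Proof:* a) We first show that $B_f$ is regular on each cuspidal family of $\Phi$. Choose $\phi$ with integral 1. By Proposition 2, (2.6) and (2.11), we have $B_f(t)=L(1,t,\mathrm{As})\,p(t)$, where
$$p(t)=\Big[L(s,t^\vee,\mathrm{As})^{-1}\,Z_\phi\big(s,W_{f,t}(1,\cdot)\big)\Big]_{s=1}$$
is regular.

In each factor, write $t=\{\rho_i,\rho_i^*,\sigma_j\}$ as in (2.4). The Asai factor of $t$ is the product of the Asai factors of its members and of the factors $L(s,\tau\times\overline{\tau'})$ over unordered pairs of members, the bar denoting Galois conjugation. So the zeros of $L(1,t,\mathrm{As})^{-1}$ on the torus are simple, and lie on the following distinct hypersurfaces:

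- $\rho_i\nu\simeq\rho_j$ with $i\ne j$, or $\rho_i\nu^{\pm1}\simeq\rho_j^*$ with $i<j$;
- $\rho_i\nu^{\pm1}\simeq\sigma_j$;
- $\rho_i\nu^{\pm1/2}\simeq\sigma$, where $\sigma$ is good.

On such a hypersurface, define $t'$ by joining the cuspidal representations involved into segments. In the first case they give a segment of length two and its conjugate contragredient. In the second they give $[\sigma_j\nu^{-1},\sigma_j\nu]$, and in the third $[\sigma\nu^{-1/2},\sigma\nu^{1/2}]$.

Each irreducible component of the hypersurface has a point where $t'$ is tempered. Hence $L(1,t'^\vee,\mathrm{As})$ is finite on a dense open subset of it. Since $W_{f,t}=W_{f,t'}$, Proposition 2 shows that $Z_\phi(s,W_{f,t}(1,\cdot))$ has no pole at $s=1$ on that subset. So $p$ vanishes on the hypersurface, and $B_f$ is regular.

By (2.5), there is $z_f\in\mathfrak Z$ which agrees with $B_f$ on the cuspidal families of $\Phi$. Fix a tempered $t\in\Phi$ and put $x=t^0$. It remains to show that $z_f(x)=B_f(t)$.

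b) Let $\xi$ be the Whittaker functional of $S(x)$. Since $\xi$ defines an embedding of $S(x)$, the map
$$\mathcal H\to S(x)^\vee,\qquad f\mapsto\xi\circ S(x)(f)\tag{6.1}$$
is surjective. We claim that $f\mapsto B_f(t)$ and $f\mapsto z_f(x)$ both factor through it.

The representation $\pi(t)$ is the only generic constituent of $S(x)$. As $S(x)$ embeds in the Whittaker functions, $\pi(t)$ is a subrepresentation, on which $\xi$ is non-zero. This gives the claim for $B_f(t)$.

Next, parametrize the family of $x$ in $\Phi$ by representations $I_\chi$ with $I_{\chi_0}=S(x)$, and put $\xi_\chi(v)=(w_\chi v)(1)$. Let $f$ be right $K$-invariant and in the kernel of (6.1). Choose right $K$-invariant functions $f_j$ whose images form a basis of $(S(x)^\vee)^K$. Then
$$\xi_\chi\circ I_\chi(f)=\sum_jc_j(\chi)\;\xi_\chi\circ I_\chi(f_j),$$
where the $c_j$ are rational functions, regular and zero at $\chi_0$. Hence $z_f=\sum_jc_jz_{f_j}$ at the tempered points of a Zariski neighbourhood of $\chi_0$, and so on the whole neighbourhood. Therefore $z_f(x)=0$, which proves the claim.

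Our two linear forms thus define elements of $\operatorname{Hom}_H(S(x)^\vee,\eta)$.

c) This space has dimension at most one. To see it, we may assume that $G$ has one factor and, after a twist, that $\eta=1$. Write
$$S(x)^\vee=\tau_1\nu^{s_1}\times\dots\times\tau_k\nu^{s_k},$$
where the real numbers $s_i$ are distinct and each $\tau_i$ is a product of unitary cuspidal representations. In particular $\tau_i$ is irreducible.

We use the geometric lemma for $H$ (cf. [JLR], [M2]). The $H$-orbits on the flag variety are indexed by the symmetric matrices $(m_{ij})$ of non-negative integers whose row sums are the degrees of the $\tau_i$. The contribution of an orbit is at most the space of linear forms on the normalized Jacquet module of $\bigotimes\tau_i\nu^{s_i}$ of type $(m_{ij})$ which are invariant under
$$\prod_iGL_{m_{ii}}(F)\times\prod_{i<j}GL_{m_{ij}}(E).$$
Here $GL_{m_{ij}}(E)$ is embedded by $g\mapsto(g,\bar g)$ in the blocks $(i,j)$ and $(j,i)$.

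The exponents of the $\tau_i$ are unitary. So the central characters force $m_{ij}=0$ unless $s_i+s_j=0$. At most one matrix remains, and it has one non-zero entry in each row. Its contribution has dimension at most one, by Schur's lemma and Flicker's multiplicity one theorem [F].

d) In Proposition 1 (ii), choose $\varphi'$ and $f_0$ with $\beta(\varphi')\ne0$ and $W_{f_0,t}(1,1)\ne0$. For the resulting $f$, the function $B_f$ is the restriction of $\beta(\varphi')W_{f_0,\cdot}(1,1)\in\mathfrak Z$. Thus $z_f(x)=B_f(t)\ne0$ for this $f$. By c), the two linear forms are equal. $\square$

## 7. Proof of the Paley–Wiener theorem

### 7.1. Divisibility by the adjoint factor

**Proposition 6.** *Let $\mathcal O$ be a family of $\Phi$. Let $z\in\mathfrak Z$ vanish at all $t\in\Phi$ with $h(t)>h(\mathcal O)$. Then the restriction of $z$ to $\mathcal O$ belongs to $L(1,t,\mathrm{Ad})^{-1}\mathbb C[\mathcal O]$.*

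*Proof:* Represent a point of $\mathcal O$ by a Weil–Deligne parameter $(r,Y_0)$ with values in $\widehat U\rtimes\operatorname{Gal}(E/F)$. Let $\mathsf G\subset\widehat U$ be the centralizer of the finite group $r(I_F)$. It is reductive. Let $\mathfrak g$ be its Lie algebra and $d=\dim\mathfrak g$.

Put $C=\mathsf G\,r(\mathrm{Fr})$, where $\mathrm{Fr}$ is a geometric Frobenius. Let $\mathcal V\subset C\times\mathfrak g$ be the zero scheme of
$$\Theta(\sigma,Y)=\operatorname{Ad}(\sigma)Y-q^{-1}Y.$$
It classifies the Weil–Deligne parameters $(r_\sigma,Y)$ which agree with $r$ on $I_F$. By [BG], §2.3:

> **(7.1)** The scheme $\mathcal V$ is reduced, of pure dimension $d$. The $d$ coordinates of $\Theta$ form a regular sequence at each of its points.

After Frobenius semisimplification, each point of $\mathcal V$ gives an element of $\Phi$. Its height is the sum of the squares of the sizes of the Jordan blocks of $Y$.

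The function induced by $z$ on $C$ is regular. Indeed, let $c$ be a cuspidal class with base point $\rho$, viewed as a representation of $W_E$. Then $o(\rho)\Sigma_{c,j}$ is the trace of $\mathrm{Fr}_E^{\,o(\rho)j}$ on $\operatorname{Hom}_{I_E}(\rho,r_\sigma)$.

Let $\mathfrak o$ be the $\mathsf G$-orbit of $Y_0$, and let $\mathcal V_{\mathfrak o}$ be the set of points of $\mathcal V$ with $Y\in\mathfrak o$. It is a homogeneous bundle over $\mathfrak o$, whose fibre is a coset of the centralizer of $Y_0$. So it is smooth of dimension $d$.

Fix a point of $\mathcal V_{\mathfrak o}$, and local equations $y_1,\dots,y_d$ of $\mathcal V_{\mathfrak o}$ in $C\times\mathfrak g$ at that point. Write $\Theta_i=\sum_jM_{ij}y_j$.

a) *On $\mathcal V_{\mathfrak o}$, $\det M$ is a unit times $L(1,\mathrm{Ad})^{-1}$.* At a point $(\sigma,Y)$ of $\mathcal V_{\mathfrak o}$, the differential of $\Theta$ is
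$$(\alpha,w)\mapsto q^{-1}[\alpha,Y]+(\operatorname{Ad}\sigma-q^{-1})w.$$
It maps the tangent space of $C\times\mathfrak o$ onto $[\mathfrak g,Y]$, with kernel the tangent space of $\mathcal V_{\mathfrak o}$. On $\mathfrak g/[\mathfrak g,Y]$ it induces $\operatorname{Ad}\sigma-q^{-1}$. The trace form identifies the dual of this quotient with $\ker(\operatorname{ad}Y|_{\mathfrak g})$. Hence, up to a unit,
$$\det M=\det\big(1-q^{-1}\operatorname{Ad}\sigma\ \big|\ \ker(\operatorname{ad}Y|_{\mathfrak g})\big)=L(1,\mathrm{Ad})^{-1}.$$

b) *Near the chosen point, $z$ vanishes on $\mathcal V\smallsetminus\mathcal V_{\mathfrak o}$.* At such a point, $Y$ lies in an orbit $\mathfrak o'\ne\mathfrak o$ whose closure contains $\mathfrak o$.

Averaging over $r(I_F)$ gives $\mathfrak g\cap[\operatorname{Lie}\widehat U,Y_0]=[\mathfrak g,Y_0]$. So $\mathfrak g\cap\widehat U\cdot Y_0$ has dimension $\dim\mathfrak o$ at $Y_0$, and cannot contain $\mathfrak o'$. The Jordan type of $Y$ therefore strictly dominates that of $Y_0$, and the height is greater than $h(\mathcal O)$.

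c) By b), each $zy_j$ vanishes on $\mathcal V$ near the chosen point. As $\mathcal V$ is reduced, $z$ lies in the colon ideal $(\Theta):(y)$. For two regular sequences of the same length, this ideal is $(\Theta)+(\det M)$ (cf. [BrH], §2.3). By a), $z$ is divisible by $L(1,\mathrm{Ad})^{-1}$ in every local ring of $\mathcal V_{\mathfrak o}$.

Finally, the unramified twists defining $\mathcal O$ multiply $r(\mathrm{Fr})$ by elements of a torus centralizing $(r,Y_0)$. They give a morphism from a finite cover of the torus of $\mathcal O$ to $\mathcal V_{\mathfrak o}$. Thus $z\,L(1,t,\mathrm{Ad})$ is regular on this cover, and hence on $\mathcal O$. $\square$

### 7.2. Proof of Theorem 1

We first check that $I_f^Z$ extends to an element of $PW(L)$. It vanishes outside finitely many Bernstein components. In the split case, the rest is Proposition 2.

In the non-split case, each coefficient of $I_f^Z$ is a finite combination of functions $B_{f^{a,1}}$, by (3.1) and Definition 1. By Proposition 5, it is the restriction of an element of $\mathfrak Z$. This extends $I_f^Z$ to $\Phi$ and gives condition 2. Condition 1 follows from Lemma 1.

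Let $\mathcal I\subset PW(L)$ be the $\mathbb C[X^{\pm1}]$-module generated by the $I_f^Z$. For a family $\mathcal O$ of $\Phi$, put
$$\Lambda(\mathcal O)=\frac{L(s,t)}{L(1,t,\mathrm{Ad})}\;\mathbb C[\mathcal O][X^{\pm1}].$$
We have:

> **(7.2)** Every element of $\Lambda(\mathcal O)$ is the restriction of an element of $\mathcal I$ which vanishes on all other families of $\Phi$ of height $\ge h(\mathcal O)$.

Indeed, let $\widetilde{\mathcal O}$ be the family of $\mathcal M$ containing $\mathcal O$, and let $p\in\mathbb C[\mathcal O][X^{\pm1}]$. By (2.5), we can extend $p$ to $\widetilde{\mathcal O}$ so that it vanishes on the other families of $\Phi$ in $\widetilde{\mathcal O}$. We apply Proposition 4 to this extension.

In the split case, we take $\mathcal Z'=\{Z_{RS}\}$ and set $s'=s$. Here $D(t)=L(1,t,\mathrm{Ad})^{-1}$.

In the non-split case, we take for $\mathcal Z'$ the integrals (2.10) and set $s'=1$ at the tempered points of $\Phi$. By (2.11), the result belongs to $\mathcal I$. By (2.6), $L(1,t^\vee,\mathrm{As})D(t)=L(1,t,\mathrm{Ad})^{-1}$. This proves (7.2).

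Conversely:

> **(7.3)** If $A\in PW(L)$ vanishes on the families of height $>h(\mathcal O)$, its restriction to $\mathcal O$ belongs to $\Lambda(\mathcal O)$.

Expand $A=\sum_kA_kX^k$. Each $A_k$ is regular on the cuspidal families of $\Phi$ and satisfies $A_k(t)=A_k(t^0)$. By (2.5), it is the restriction of an element of $\mathfrak Z$. By Proposition 6, it is divisible on $\mathcal O$ by $L(1,t,\mathrm{Ad})^{-1}$. The same then holds for the finitely many non-zero coefficients of $L^{-1}A$. This proves (7.3).

Now let $A\in PW(L)$ be non-zero, and choose $\mathcal O$ of maximal height among the families where $A\ne0$. By (7.3) and (7.2), we can subtract an element of $\mathcal I$ so as to make $A$ vanish on $\mathcal O$, without changing it on the other families of height $\ge h(\mathcal O)$. We argue by induction on the maximal height, then on the number of families of that height in the support. This gives $A\in\mathcal I$. $\square$

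### 7.3. Proof of Theorem 2 and of the Corollary

Write $I_{f'}$ for $I_{f'}^{Z_{RS}}$. By Theorem 1, the functions $A(1/2,\cdot)$ are exactly the functions $I_{f'}(1/2,\cdot)$, $f'\in\mathcal H$.

In the split case, $J_t(f)=c\,I_f(1/2,t)$, where $c\ne0$ depends only on the measures ([SV], §18.4; [Zh2], Proposition 4.10). This proves the theorem in that case.

In the non-split case, $I_{f'}(1/2,t)$ is the Jacquet–Rallis relative character of $\pi(t)$. We use three known results.

- For tempered $t$, exactly one pair $(V,\pi)$, with $\pi$ in the packet of $t$, has $J_\pi\ne0$ [BP1].
- Every pair $(f_V)$ matches some $f'\in\mathcal H$, and every $f'$ matches some pair $(f_V)$ [Zh1].
- There are constants $\kappa_V\ne0$, independent of $t$, such that $I_{f'}(1/2,t)=\kappa_VJ_\pi(f_V)$ for matching functions and for this pair $(V,\pi)$ ([BP2], Theorem 5.4.1, where both sides are indexed by the contragredients).

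Thus $I_{f'}(1/2,t)=J_t\big((\kappa_Vf_V)_V\big)$ for matching functions, and Theorem 2 follows. $\square$

We turn to the Corollary. By (7.2), every function of the stated form occurs.

Conversely, suppose that $J_t(f)=A(1/2,t)$ vanishes in heights $>h(\mathcal O)$. If $A$ itself does not, let $\mathcal O'$ be a family of maximal height in its support. By (7.3), $A|_{\mathcal O'}\in\Lambda(\mathcal O')$. Since it vanishes at $s=1/2$, it belongs to $(X-q^{-1/2})\Lambda(\mathcal O')$.

By (7.2), we can remove it by subtracting an element of $(X-q^{-1/2})\mathcal I$, which does not change $A(1/2,\cdot)$. After finitely many such steps, $A$ vanishes in heights $>h(\mathcal O)$, and (7.3) applies. $\square$

**Remark 1.** An element of $\mathfrak Z$ supported on finitely many components defines an element of $PW(L)$ independent of $s$. So its restriction to the tempered parameters of $U$ is of the form $t\mapsto J_t(f)$.

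## 8. On the symmetric space $GL_m(F)\backslash GL_m(E)$

Let $E/F$ be quadratic, $G=GL_m(E)$ and $U=U_m$. For tempered $t\in\Phi$, the distribution
$$F_t(f)=(\beta\otimes\beta)\,W_{f,t}$$
is the relative character of $\pi(t)$ for $(H,\eta)$ on both sides. A twist by a character of $G$ reduces it to the case $\eta=1$.

**Theorem 3.** *The functions $t\mapsto F_t(f)$, $f\in C_c^\infty(GL_m(E))$, are exactly the functions $A(1,t)$ with $A\in PW\big(L(\cdot,\cdot,\mathrm{As})\big)$. Those which vanish in heights $>h(\mathcal O)$ give on $\mathcal O$ exactly the elements of*
$$\frac{L(1,t,\mathrm{As})}{L(1,t,\mathrm{Ad})}\;\mathbb C[\mathcal O].$$

*Proof:* Apply Theorem 1 with $\mathcal Z$ the set of integrals (2.10). By (2.11), $I_f^{Z_\phi}(1,t)=F_t(f)\int\phi$. This gives the first assertion. The second is proved as the Corollary, with $s=1$ in place of $s=1/2$. $\square$
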